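\documentclass[12pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand\eps{\varepsilon}
\newcommand\Z{\mathbb{Z}}
\newcommand\E{\mathbb{E}}
\newcommand\Prb{\mathbb{P}}
\newcommand\cD{\mathcal{D}}
\newcommand\pmax{p_{\mathrm{max}}}
\DeclareMathOperator*{\avg}{avg}
\DeclareMathOperator{\Var}{Var}

\title{A short proof of the sharp bound for 1-independent
percolation in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A random spanning subgraph of a graph $G$ is 1-independent if its
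restrictions to vertex-disjoint sets of edges are independent. Let
$\pmax(G)$ be the edge probability above which every such random subgraph
percolates. Balister, Johnston, Savery, and Scott gave a computer-assisted
proof that $\lim_{n\to\infty}\pmax(\Z^n)\le0.5847$.

We give a short entropy proof which needs no computation and yields the
stronger bound $4-2\sqrt3=0.535898\dots$. This matches a lower bound of
Day, Falgas-Ravry, and Hancock, and so determines the limit, answering a
question of Balister and Bollob\'as.
\end{abstract}

\section{Introduction}

In a \emph{bond percolation model} on a graph $G$, each edge is given a
random state, \emph{open} or \emph{closed}. The components of the spanning
subgraph formed by the open edges are called \emph{clusters}, and the
model \emph{percolates} if with positive probability some cluster is
infinite. The model is \emph{1-independent} if, whenever two sets of edges
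have no endpoint in common, the states on one set are independent of those
on the other. Such models arise from renormalisation, and are a standard
means of bounding critical probabilities~\cite{BBW}.

Write $\cD_{\ge p}(G)$ for the set of 1-independent models on $G$ whose
edge probabilities are all at least $p$. Balister and Bollob\'as~\cite{BB}
introduced the threshold
\[
 \pmax(G)=\sup\{p:\cD_{\ge p}(G)\text{ contains a model which does not
 percolate}\}
\]
and asked for the limit of the non-increasing sequence $\pmax(\Z^n)$.

Day, Falgas-Ravry, and Hancock~\cite{DFH} showed that
$\pmax(\Z^n)\ge4-2\sqrt3$ for every $n\ge2$. Falgas-Ravry and
Pfenninger~\cite{FP} proved that $\pmax(\Z^2\times K_n)\to4-2\sqrt3$, and
conjectured that the complete graph can be replaced by the hypercube $Q_n$
on $\{0,1\}^n$. The best previous upper bound on the limit is the main
theorem of Balister, Johnston, Savery, and Scott~\cite{BJSS}:
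\[
 \lim_{n\to\infty}\pmax(\Z^n)\le0.5847.
\]
Their proof iterates a renormalisation to reach a class of site--bond
models, and finds a giant component in these by constructing many disjoint
paths. To start the iteration, two linear programs over the $2^{12}$
spanning subgraphs of $Q_3$ are solved by computer. We replace all three
stages by one direct argument, which also gives the optimal constant.

\begin{theorem}\label{thm:lattice}
Let $p\in(4-2\sqrt3,1]$. If $n$ is sufficiently large, then all models in
$\cD_{\ge p}(\Z^2\times Q_n)$ percolate. Consequently,
\[
 \lim_{n\to\infty}\pmax(\Z^n)\le4-2\sqrt3<0.5847.
\]
\end{theorem}

With the lower bound from~\cite{DFH}, this shows that the limit equals
$4-2\sqrt3$ and proves the conjecture above. It also implies the general
criterion from which the bound $0.5847$ is derived in~\cite{BJSS}; see
Corollary~\ref{cor:criterion}. The separate bounds on $\pmax(\Z^2)$ in that
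paper are neither used nor reproved here.

Theorem~\ref{thm:lattice} follows quickly from a result on the hypercube.
For $p\ge\frac12$, put
\[
 \theta(p)=\tfrac12\big(1+\sqrt{2p-1}\big),
\]
the larger root of $\theta^2+(1-\theta)^2=p$. By the \emph{halves} of
$Q_n$ we mean the sets $\{x:x_1=0\}$ and $\{x:x_1=1\}$.

\begin{theorem}\label{thm:cube}
Fix $p\in(4-2\sqrt3,1]$ and $\eps>0$. With probability $1-o(1)$, uniformly
over the models in $\cD_{\ge p}(Q_n)$, there is a cluster containing a
proportion at least $\theta(p)-\eps$ of each half of $Q_n$.
\end{theorem}

The proportion $\theta(p)$ was predicted in~\cite{FP}. It is best possible
because of the \emph{signs model}, in which vertices are independently
positive with probability $\theta(p)$ and negative otherwise, and the open
edges are those joining equal signs.

To prove Theorem~\ref{thm:cube}, we label vertices by their clusters and
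reveal a small random sample of the labels. This makes the labels of
neighbouring vertices almost independent, and hardly changes the edge
probabilities. An elementary inequality then shows that the most likely
label is the same almost everywhere.

Several ingredients come from earlier work. Removing correlations by
revealing a random sample is the `pinning' method of
Montanari~\cite{Montanari} and of Raghavendra and Tan~\cite{RT};
see~\cite{BV} for a multivariate version. Combining the small number of
large components with isoperimetry goes back to Ajtai, Koml\'os, and
Szemer\'edi~\cite{AKS}. The threshold enters through the inequality
$\theta(p)\sqrt p>1-p$, as it does in~\cite{FP}, and our passage from the
cube to the lattice is the one used there for $K_n$. A similar passage is
made in~\cite{BJSS}.

We prove Theorem~\ref{thm:cube} in Section~\ref{sec:cube} and deduce
Theorem~\ref{thm:lattice} in Section~\ref{sec:lattice}.
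Section~\ref{sec:open} records two remaining questions.

\subsection{Notation and preliminaries}

Let $[n]=\{1,\dots,n\}$. Vertices of a cube are added modulo 2, and an edge
has \emph{direction} $j$ if its ends differ by the $j$th unit vector
$e_j$. The \emph{density} of $A$ in $U$ is $|A\cap U|/|U|$. We write
$\avg$ for an average over a finite set, and $x_+$ for $\max\{x,0\}$. An
event holds \emph{with high probability} if its probability tends to 1 as
$n\to\infty$. All asymptotic estimates are uniform in the model. Note
that, by induction, 1-independence gives mutual independence for any
finite family of pairwise vertex-disjoint edge sets.

We use the basic properties of entropy $H$ and mutual information $I$,
with natural logarithms (see~\cite{CT}). If $\xi=(\xi_1,\dots,\xi_k)$ has
independent coordinates and $W$ is any random variable, all taking
finitely many values, then subadditivity gives
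\begin{equation}\label{eq:info}
 \sum_j I(\xi_j;W)=H(\xi)-\sum_jH(\xi_j\mid W)\le I(\xi;W)\le H(W).
\end{equation}
Let $\delta(U,V)$ be the total variation distance between the law of
$(U,V)$ and the product of its marginals, that is, the largest difference
between the probabilities they give to an event. Pinsker's inequality
states that
\begin{equation}\label{eq:pinsker}
 \delta(U,V)\le\sqrt{I(U;V)/2}.
\end{equation}
When $U$ is the indicator of an event $F$, we have
$\delta(U,V)=\E|\Prb(F\mid V)-\Prb(F)|$.

We also need a weak form of Harper's vertex-isoperimetric
theorem~\cite{Harper}: a set of density $\alpha$ in $Q_k$ has at least
$\alpha(1-\alpha)2^k/\sqrt k$ neighbours outside itself. A short inductive
proof is given in~\cite[Section~2]{CEK}.

\begin{lemma}\label{lem:iso}
Deleting $o(2^k/\sqrt k)$ vertices from $Q_k$ leaves a component with
$(1-o(1))2^k$ vertices.
\end{lemma}
\begin{proof}
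Suppose that $\gamma2^k/\sqrt k$ vertices are deleted, where
$\gamma=o(1)$. The density $\alpha$ of any union of the remaining
components satisfies $\alpha(1-\alpha)\le\gamma$, so $\alpha\le2\gamma$ or
$\alpha\ge1-2\gamma$. Adding the components one at a time, we find one of
density at least $1-4\gamma$.
\end{proof}

\section{Giant component in $Q_n$}\label{sec:cube}

Throughout this section $n$ is large and a model in $\cD_{\ge p}(Q_n)$ is
fixed. Given a set of directions $J\subseteq[n]\setminus\{1\}$, write
\[
 Q_n=B\times S,\qquad B=\{0,1\}^{[n]\setminus J},\qquad S=\{0,1\}^J.
\]
We call the subcubes $\{b\}\times S$ \emph{fibres} and the subcubes
$B\times\{z\}$ \emph{layers}. For $h\in\{0,1\}$ let
$B_h=\{b\in B:b_1=h\}$. Set $d=\lceil10\log_2n\rceil$.

\begin{definition}
A vertex $v$ is \emph{$J$-large} if its component in the open subgraph of
its fibre has at least $2^d$ vertices. In this case its \emph{label}
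$X(v)$ is the lexicographically first vertex of its cluster in the whole
of $Q_n$. Otherwise, $X(v)=*$. An edge is \emph{$J$-loose} if it is open
and at least one of its ends is not $J$-large.
\end{definition}

The edge states in different fibres are independent, and those in one
fibre determine its labels up to one choice for each large component.
There are few such components, so the labels in different fibres share
little information. The next proposition turns this into approximate
pairwise independence within a random layer.

\begin{proposition}\label{prop:pin}
For every $J$ there exist a uniformly random $z\in S$, independent of the
edge states, and a finitely-valued random variable $Y$ which determines
$z$, with the following properties. Put $X_b=X(b,z)$, and let
$\delta_{b,b'}$ be the value of $\delta(X_b,X_{b'})$ under
$\Prb(\,\cdot\mid Y)$. For an edge $bb'$ of $B$, let $p_{b,b'}$ be the
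probability, given $Y$, that its copy in layer $z$ is open. Then
\begin{enumerate}[label=\textup{(\alph*)}]
 \item $\E\avg_{b\in B}\delta_{b,b+w}\le n^{-2}$ for each non-zero
 $w\in B$; and
 \item $\E\avg_{b\in B}(p-p_{b,b+e_j})_+\le n^{-2}$ for each
 $j\in[n]\setminus J$.
\end{enumerate}
\end{proposition}

We first deduce Theorem~\ref{thm:cube}, and prove the proposition in
Section~\ref{sec:pin}.

\subsection{Proof of Theorem~\ref{thm:cube}}

We need two lemmas. The first chooses $J$ so that some direction has few
loose edges and a random layer is representative of the cube.

\begin{lemma}\label{lem:choice}
There exist $J\subseteq[n]\setminus\{1\}$ with $|J|\le n^{3/4}$ and a
direction $i\notin J\cup\{1\}$, depending only on the model, such that the
following hold.
\begin{enumerate}[label=\textup{(\roman*)}]
 \item The expected proportion of edges in direction $i$ which are
 $J$-loose is $O(n^{-3/4}\log n)$.
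 \item Let $z\in S$ be uniform and independent of the edge states. With
 high probability, for every cluster $C$ and both $h\in\{0,1\}$, the
 densities of $C$ in $B_h\times\{z\}$ and in $B_h\times S$ differ by at
 most $n^{-1/10}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take disjoint sets $D_1,\dots,D_r\subseteq[n]\setminus\{1\}$ of size
$m=\lfloor n^{3/4}\rfloor$, where $r=\lfloor(n-1)/m\rfloor$. Recall that a
non-empty subgraph of a cube with minimum degree at least $d$ has at least
$2^d$ vertices. (Split it along the direction of any of its edges, and
apply induction on $d$ to both parts.)

Fix $s\in[r]$. From the graph of open edges with directions in $D_s$,
repeatedly delete a vertex of degree at most $d$. This removes at most
$d2^n$ edges. For any $i\in D_s$, each surviving vertex has at least $d$
surviving edges in directions other than $i$, so every surviving vertex is
$(D_s\setminus\{i\})$-large. Thus every $(D_s\setminus\{i\})$-loose edge
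in direction $i$ has been removed. Taking expectations and averaging over
$i$, we find $i_s\in D_s$ such that, with $J_s=D_s\setminus\{i_s\}$, the
expected number of $J_s$-loose edges in direction $i_s$ is at most
$d2^n/m$. Each pair $(J_s,i_s)$ therefore satisfies~(i).

For $A\subseteq Q_n$ and $x\in Q_n$, let $g_{A,s}(x)$ be the density of
$A$ among the vertices agreeing with $x$ on $J_s$, minus $|A|/2^n$. This
is the orthogonal projection of $\mathbf 1_A$ onto the space of mean-zero
functions of the coordinates in $J_s$. These $r$ spaces are orthogonal,
since the $J_s$ are disjoint, so
\[
 \sum_{s=1}^r\avg_x g_{A,s}(x)^2\le|A|/2^n.
\]
Now sum over the non-empty sets $A$ obtained by intersecting a cluster
with a half. These partition $Q_n$, so some $s$ satisfies
$\E\avg_x\sum_Ag_{A,s}(x)^2\le1/r$. For $J=J_s$, the differences in (ii)
are the numbers $2|g_{A,s}(x)|$ with $x$ in layer $z$. By Markov's
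inequality, the probability that any of them exceeds $n^{-1/10}$ is at
most $4n^{1/5}/r=o(1)$.
\end{proof}

The second lemma is the only place where the value $4-2\sqrt3$ matters.
Let $\mu$ and $\nu$ be \emph{subprobability vectors} on a finite set,
meaning that each has non-negative entries with sum at most 1. Define
\[
 a(\mu,\nu)=\sum_\lambda\mu(\lambda)\nu(\lambda),\qquad
 c(\mu,\nu)=\sum_{\lambda\ne\lambda'}\mu(\lambda)\nu(\lambda').
\]
These are the probabilities that two independent labels agree and clash
respectively, where the missing mass represents $*$, which does neither.

\begin{lemma}\label{lem:square}
Let $\rho\in(4-2\sqrt3,1]$ and let $\mu,\nu,\mu',\nu'$ be subprobability
vectors on the same finite set, with $a(\mu,\nu)\ge\rho$.
\begin{enumerate}[label=\textup{(\roman*)}]
 \item There is a unique $\ell$ with
 $\sqrt{\mu(\ell)\nu(\ell)}\ge\theta(\rho)$. We call it the \emph{leader}
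 of $(\mu,\nu)$.
 \item If also $a(\mu',\nu')\ge\rho$ and
 $c(\mu,\mu'),\,c(\nu,\nu')\le1-\rho$, then $(\mu,\nu)$ and $(\mu',\nu')$
 have the same leader.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $\theta=\theta(\rho)$ and
$x_\lambda=\sqrt{\mu(\lambda)\nu(\lambda)}$, so that $\sum x_\lambda\le1$
and $\sum x_\lambda^2\ge\rho$. The largest entry $x_\ell$ satisfies
$x_\ell\ge\sum x_\lambda^2>\frac12$ and $x_\ell^2+(1-x_\ell)^2\ge\rho$.
Hence $x_\ell\ge\theta$, and no other entry is this large as
$\theta>\frac12$. This proves (i).

For (ii), put $y_\lambda=\sqrt{\mu'(\lambda)\nu'(\lambda)}$ and suppose
that the leader of $(\mu',\nu')$ is not $\ell$. Each of the plane vectors
\[
 u=\Big(x_\ell,\ \sum_{\lambda\ne\ell}x_\lambda\Big),\qquad
 v=\Big(\sum_{\lambda\ne\ell}y_\lambda,\ y_\ell\Big)
\]
has length at least $\sqrt\rho$, first coordinate at least $\theta$, and
second coordinate in $[0,1-\theta]$. The angle between them is therefore
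at most that between $(1,0)$ and $(\theta,1-\theta)$, whose cosine is
$\theta/\sqrt\rho$. Using the Cauchy--Schwarz inequality, we obtain
\[
 \theta\sqrt\rho\le u\cdot v
 \le\sum_{\lambda\ne\lambda'}x_\lambda y_{\lambda'}
 \le\sqrt{c(\mu,\mu')\,c(\nu,\nu')}\le1-\rho.
\]
At $\rho=4-2\sqrt3$ we have $\sqrt\rho=\sqrt3-1$ and
$\theta=(3-\sqrt3)/2$, so both $\theta\sqrt\rho$ and $1-\rho$ equal
$2\sqrt3-3$. The former increases with $\rho$ and the latter decreases,
which gives a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cube}]
Choose $\rho\in(4-2\sqrt3,p)$ with $\theta(\rho)>\theta(p)-\eps$, and let
$\eta=(p-\rho)/3$. Take $J$ and $i$ from Lemma~\ref{lem:choice}, and then
$z$ and $Y$ from Proposition~\ref{prop:pin}. For $b\in B$, define a
subprobability vector on the labels other than $*$ by
$\mu_b(\lambda)=\Prb(X_b=\lambda\mid Y)$.

Call an edge $bb'$ of $B$ \emph{typical} if $\delta_{b,b'}\le\eta$ and
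$p_{b,b'}\ge p-\eta$. The ends of an open edge lie in the same cluster, so
their labels cannot clash. Hence every typical edge satisfies
\begin{equation}\label{eq:clash}
 c(\mu_b,\mu_{b'})\le1-p_{b,b'}+\delta_{b,b'}\le1-\rho.
\end{equation}
Call the edges of $B$ in direction $i$ \emph{rungs}. A rung is \emph{good}
if all edges of $B$ which meet it, including itself, are typical, and the
probability given $Y$ that its copy in layer $z$ is $J$-loose is at most
$\eta$. Whether a rung is good depends only on $Y$. The ends of an open
edge which is not $J$-loose share a label other than $*$, so every good
rung $bb'$ satisfies
\begin{equation}\label{eq:agree}
 a(\mu_b,\mu_{b'})\ge p_{b,b'}-\eta-\delta_{b,b'}\ge\rho.
\end{equation}
Regard two rungs as adjacent if they are opposite sides of a square of
$B$. The rungs then form a cube of dimension $n-|J|-1=(1-o(1))n$. By
\eqref{eq:clash}, \eqref{eq:agree}, and Lemma~\ref{lem:square}, each good
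rung has a leader, and adjacent good rungs have the same leader.

By Proposition~\ref{prop:pin} and Markov's inequality, the expected
proportion of atypical edges in each direction of $B$ is at most
$2/(\eta n^2)$. Each such edge meets at most two rungs. Moreover, the copy
in layer $z$ of a uniformly random rung is a uniformly random edge in
direction $i$, independent of the edge states. So by
Lemma~\ref{lem:choice}(i) and Markov's inequality again, the expected
proportion of rungs which are not good is at most
\[
 \frac4{\eta n}+\frac1\eta\,O(n^{-3/4}\log n)=o(n^{-2/3}).
\]
With high probability this proportion is at most $n^{-2/3}$. In that case,
by Lemma~\ref{lem:iso}, a proportion $1-o(1)$ of the rungs are good and
have a common leader $\ell=\ell(Y)$. (Otherwise let $\ell$ be any fixed
vertex.) For each of these rungs $bb'$,
\[
 \tfrac12\big(\mu_b(\ell)+\mu_{b'}(\ell)\big)
 \ge\sqrt{\mu_b(\ell)\mu_{b'}(\ell)}\ge\theta(\rho).
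\]

For $h\in\{0,1\}$, let $Z_h$ be the proportion of $b\in B_h$ with
$X_b=\ell$. Since $i\ne1$, the set $B_h$ is partitioned by half of the
rungs, so $\E[Z_h\mid Y]\ge\theta(\rho)-o(1)$ with high probability. Given
$Y$, the indicators of $X_b=\ell$ and $X_{b'}=\ell$ have covariance at
most $\delta_{b,b'}$. Summing Proposition~\ref{prop:pin}(a) over $w$ gives
\[
 \E\Var(Z_h\mid Y)\le\frac{|B_h|+|B|^2n^{-2}}{|B_h|^2}=o(1).
\]
By Chebyshev's inequality, with high probability $Z_0$ and $Z_1$ are both
at least $\theta(\rho)-o(1)$. All vertices labelled $\ell$ lie in a single
cluster. By Lemma~\ref{lem:choice}(ii), with high probability this cluster
has density at least $\theta(\rho)-o(1)>\theta(p)-\eps$ in each half of
$Q_n$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:pin}}\label{sec:pin}

We reveal the labels in a sequence of random layers, and use the chain
rule to choose where to stop.

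\begin{proof}[Proof of Proposition~\ref{prop:pin}]
Let $T=\lceil|S|n^{-5}\rceil$. Choose $z_1,\dots,z_T\in S$ uniformly,
independently of each other and of the edge states, and put
\[
 R_t=(X(b,z_t))_{b\in B},\qquad R_{<t}=(R_1,\dots,R_{t-1}),\qquad
 Y_t=(z_1,\dots,z_t,R_{<t}).
\]
Note that a label takes at most $2^n+1\le e^n$ values.

For the moment, regard $z_1,\dots,z_T$ as fixed. Let $\xi_b$ record the
edge states inside the fibre $\{b\}\times S$, let
$W_b=(X(b,z_t))_{t\le T}$, and let $W=(W_b)_{b\in B}$. The open subgraph
of a fibre has at most $|S|2^{-d}\le|S|n^{-10}$ components of size at
least $2^d$. The label is constant on each of these and is $*$ elsewhere,
so $H(W_b\mid\xi_b)\le|S|n^{-9}$. The $\xi_b$ are independent,
so~\eqref{eq:info} gives
\[
 H(W)\ge\sum_bI(\xi_b;W)\ge\sum_bI(\xi_b;W_b)\ge\sum_bH(W_b)-2^nn^{-9}.
\]
By the chain rule, and because conditioning does not increase entropy,
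\[
 H(W)=\sum_tH(R_t\mid R_{<t})\quad\text{and}\quad
 H(W_b)\ge\sum_tH(X(b,z_t)\mid R_{<t}).
\]
Substituting these and averaging over $z_1,\dots,z_T$ yields
\[
 \sum_{t=1}^T\Big(\sum_bH(X(b,z_t)\mid Y_t)-H(R_t\mid Y_t)\Big)
 \le2^nn^{-9}.
\]
Fix a $t$ whose term is at most $2^nn^{-9}/T\le|B|n^{-4}$, and set $z=z_t$
and $Y=Y_t$.

To prove (a), partition $B$ into the $|B|/2$ pairs $\{b,b+w\}$. By
subadditivity,
\[
 \sum_{\{b,b+w\}}I(X_b;X_{b+w}\mid Y)
 \le\sum_bH(X_b\mid Y)-H(R_t\mid Y)\le|B|n^{-4}.
\]
The average of the terms on the left is thus at most $2n^{-4}$.
Apply~\eqref{eq:pinsker} for each pair and each value of $Y$. Then (a)
follows from the concavity of the square root.

To prove (b), fix $z_1,\dots,z_{t-1}$, so that
$H(R_{<t})\le(T-1)|B|n\le2^nn^{-4}$. The $2^{n-1}$ edges $f$ of $Q_n$ in
direction $j$ form a matching, so their states are independent.
By~\eqref{eq:info}, the mutual information between the state of $f$ and
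$R_{<t}$ is at most $2n^{-4}$ on average over $f$. So~\eqref{eq:pinsker}
and concavity give
\[
 \avg_f\E\big|\Prb(f\text{ open}\mid R_{<t})-\Prb(f\text{ open})\big|
 \le n^{-2}.
\]
Now $z$ is uniform and independent of the edge states and of
$z_1,\dots,z_{t-1}$. Hence $p_{b,b+e_j}$ is the value of
$\Prb(f\text{ open}\mid R_{<t})$ at the edge $f$ joining $(b,z)$ to
$(b+e_j,z)$, and averaging over $b$ and $z$ is the same as averaging over
$f$. Since $\Prb(f\text{ open})\ge p$, we obtain (b) on averaging over
$z_1,\dots,z_{t-1}$.
\end{proof}

\section{Percolation in $\Z^n$}\label{sec:lattice}

The only fact we need about the plane is that $\pmax(\Z^2)<1$, which
follows from~\cite{LSS} or from~\cite{BBW}.

\begin{proof}[Proof of Theorem~\ref{thm:lattice}]
Consider a model in $\cD_{\ge p}(\Z^2\times Q_n)$. For each edge $uv$ of
$\Z^2$, the graph $\{u,v\}\times Q_n$ is a copy of $Q_{n+1}$ with halves
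$\{u\}\times Q_n$ and $\{v\}\times Q_n$. Declare $uv$ open if the
restriction of the model to this copy has a cluster of density greater
than $\frac12$ in both halves.

This defines a 1-independent model on $\Z^2$, because vertex-disjoint sets
of edges of $\Z^2$ correspond to vertex-disjoint subgraphs of the product.
As $\theta(p)>\frac12$, Theorem~\ref{thm:cube} shows that its edge
probabilities tend to 1 uniformly. It therefore percolates once $n$ is
large in terms of $p$.

If $uv$ and $vw$ are open, then the two corresponding clusters each
contain a strict majority of $\{v\}\times Q_n$, and so they meet. An
infinite cluster in $\Z^2$ thus gives an infinite cluster in
$\Z^2\times Q_n$. Finally, $\Z^2\times Q_n$ is a subgraph of $\Z^{n+2}$,
so $\pmax(\Z^{n+2})\le p$ for large $n$. Letting $p$ decrease to
$4-2\sqrt3$ completes the proof.
\end{proof}

We can now recover the general percolation criterion of~\cite{BJSS}.

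\begin{corollary}\label{cor:criterion}
Let $p\in(0,1]$, $k\ge1$, and $\varphi=(1+\sqrt5)/2$. If each model in
$\cD_{\ge p}(Q_k)$ is connected with probability greater than
$\varphi(1-p)^{2^{k-1}}$, then all models in $\cD_{\ge p}(\Z^n)$ percolate
when $n$ is sufficiently large.
\end{corollary}
\begin{proof}
If $p\le\frac59$, then the signs model with $\theta=\frac23$ lies in
$\cD_{\ge p}(Q_k)$. It is connected with probability
\[
 (\tfrac23)^{2^k}+(\tfrac13)^{2^k}\le\tfrac54(\tfrac49)^{2^{k-1}}
 <\varphi(1-p)^{2^{k-1}},
\]
contrary to the hypothesis. So $p>\frac59>4-2\sqrt3$, and
Theorem~\ref{thm:lattice} applies.
\end{proof}

\section{Open problems}\label{sec:open}

The dimension required by our proof grows as $p$ approaches $4-2\sqrt3$.
We therefore do not settle the stronger conjecture in~\cite{FP} that the
limit is attained.

\begin{problem}[\cite{FP}]
Does $\pmax(\Z^n)$ equal $4-2\sqrt3$ for some finite $n$?
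\end{problem}

On the hypercube, the threshold above which every 1-independent model has
a cluster of linear size with high probability is at least $\frac12$
(see~\cite{BJSS}), and Theorem~\ref{thm:cube} bounds it above by
$4-2\sqrt3$. Every step of our argument except Lemma~\ref{lem:square}(ii)
works for all $p>\frac12$.

\begin{problem}[\cite{BJSS,FP}]
Is this threshold equal to $\frac12$?
\end{problem}

\end{document}
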